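\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\calE}{\mathcal E}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title{Golod-Shafarevich quotients with property $(T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F05, 22D55; Secondary 20E18, 20F65, 46B85}

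\begin{abstract}
We prove that, for every prime $p$, every Golod-Shafarevich group has a quotient with Kazhdan's property $(T)$ which is again Golod-Shafarevich. This answers a question of Ershov. In fact, property $(T)$ can be imposed by finitely many relators of arbitrarily small total weight. With infinitely many relators one obtains a residually-$p$ Golod-Shafarevich quotient all of whose finitely generated subgroups have the fixed point property on every uniformly curved Banach space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Golod-Shafarevich groups}
Throughout the paper $p$ is a fixed prime. Let $F$ be the free group on a finite set $X$, and choose a positive integer $D(x)$ for each $x\in X$. Embed $F$ into the algebra of non-commutative power series over $\Fp$ in variables $u_x$ by $x\mapsto 1+u_x$, and give $u_x$ degree $D(x)$. For $f\in F$ let $D(f)$ be the least degree of a monomial occurring in $f-1$, with $D(1)=\infty$. We call $D$ a \emph{degree function}, and we call it \emph{standard} if $D(x)=1$ for all $x\in X$. For $S\subseteq F$ put $H_{D,S}(t)=\sum_{f\in S}t^{D(f)}$. We refer to this number as the \emph{weight} of $S$.

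\begin{Definition}
A group is \emph{generalized Golod-Shafarevich} (GGS) if it has a presentation $\la X\mid R\ra$ such that
\begin{equation}\label{eq:GS}
1-H_{D,X}(t)+H_{D,R}(t)<0
\end{equation}
for some degree function $D$ and some $t\in(0,1)$. It is \emph{Golod-Shafarevich} (GS) if $D$ can be taken standard. The same definitions apply to pro-$p$ groups.
\end{Definition}

Such groups have infinite pro-$p$ completion \cite{GSh}; see \cite{Er3} for a survey. Inequality \eqref{eq:GS} is strict, so it survives the addition of relators of small enough weight. This is how one constructs GS quotients which are torsion \cite{Go,Wi}, and many other exotic quotients \cite{EJ2}.

Property $(T)$ has so far not been obtained in this way. Golod-Shafarevich groups with $(T)$ were found by Ershov \cite{Er1} for large primes, and Ershov and Jaikin-Zapirain \cite{EJ1} gave examples for all $p\geq 67$. Ershov \cite{Er2} then proved that every GGS group has an infinite quotient with $(T)$, and by \cite[Theorem~1.3]{EJ2} this quotient can be made residually finite. Neither result says that the quotient is GGS. Whether this can be arranged is Question~4.7 of \cite{Er2}. It is shown there that for $p\geq 67$ some subgroup of finite index has a GGS quotient with $(T)$. For $p<67$ no GGS group with $(T)$ was known at all \cite[\S1.3]{Er2}, and we are not aware of later examples.

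\subsection{The main theorem}
We answer the question affirmatively for all primes, and we preserve the original Golod-Shafarevich condition as well as the generalized one.

\begin{Theorem}\label{thm:main}
Every GS (resp.\ GGS) group $\Gamma$ has a GS (resp.\ GGS) quotient with property $(T)$. This quotient is obtained from $\Gamma$ by adding finitely many relators.
\end{Theorem}

Applying this to free groups, we obtain the following.

\begin{Corollary}
For every prime $p$ and every $d\geq2$ there is a finitely presented $d$-generated Kazhdan group which is Golod-Shafarevich with respect to $p$.
\end{Corollary}

If infinitely many relators are allowed, much more can be achieved. For a real Banach space $E$, a group has \emph{property $(F_E)$} if each of its actions on $E$ by affine isometries has a fixed point. A countable group has $(T)$ if and only if it has $(F_E)$ for all Hilbert spaces $E$ \cite[Theorem~2.12.4]{BHV}. We work with Pisier's \emph{uniformly curved} spaces (see \S\ref{ss:curved}). These include Hilbert spaces and all $L^q$-spaces with $1<q<\infty$.

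\begin{Theorem}\label{thm:sub}
Every GS (resp.\ GGS) group has a residually-$p$ GS (resp.\ GGS) quotient in which every finitely generated subgroup has $(F_E)$ for every uniformly curved Banach space $E$. In particular, all finitely generated subgroups of this quotient have $(T)$.
\end{Theorem}

Infinite residually finite groups whose finitely generated subgroups all have $(T)$ were first constructed in \cite{EJ2}. For Banach fixed point properties of Steinberg groups and related groups over large finite fields, see \cite{Op1}.

Both theorems come from a statement about free groups.

\begin{Theorem}\label{thm:weight}
Let $F$ be the free group on a finite set $X$, let $D$ be a degree function on $F$, and let $t\in(0,1)$ and $\eps>0$.
\begin{itemize}
\item[(a)] There is a finite set $R'\subset F$ such that $H_{D,R'}(t)<\eps$ and $\la X\mid R'\ra$ has $(T)$.
\item[(b)] There is a set $R'\subset F$ such that $H_{D,R'}(t)<\eps$ and every finitely generated subgroup of $\la X\mid R'\ra$ has $(F_E)$ for every uniformly curved $E$.
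\end{itemize}
\end{Theorem}

Part (a) is exactly the input required by the ``naive approach'' which is described in \cite[\S1.2]{Er2} and set aside there for lack of suitable Kazhdan groups. The range of $t$ is best possible: at $t=1$ the weight is the number of relators, and a presentation of a Kazhdan group has at least as many relators as generators.

\subsection{Outline of the proof of the main theorem}
For a group $G$ put $P_1G=G$ and $P_{m+1}G=[P_mG,G](P_mG)^p$, and write $\Phi(G)=P_2G$. Most of the paper is devoted to the following result.

\begin{Theorem}\label{thm:count}
There is a constant $C$, depending only on $p$, with the following property. If $F$ is free of rank $d\geq 1$ and $m\geq1$, then there is a set $R\subset P_mF$ such that $|R|\leq C^m d$ and $F/\lla R\rra$ has $(T)$.
\end{Theorem}

What matters is that $C$ does not depend on $d$. As in \cite{Er2}, we pass to a deep subgroup of finite index, namely the subgroup of elements of degree at least $j$, where $Ct^j<1$. If its rank is $d$, the relators supplied by Theorem~\ref{thm:count} have weight at most $d(Ct^j)^m$, and this tends to $0$ as $m\to\infty$.

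Theorem~\ref{thm:count} is proved by induction on $m$. Together with the relators $R$ we carry a finite family $S$ of elements of $F$, and an inequality valid for all isometric actions of $F$. It says that averaging a point over $S$ reduces its displacement by $S$, up to an error equal to a fixed multiple of its displacement by $R$. The induction step has three parts.
\begin{itemize}
\item[(1)] Using an expander code, we give the subgroup $\la R\ra$ an inequality of the same kind, with a family $\Omega$ and with $O(|R|)$ relators lying in $\Phi(\la R\ra)$.
\item[(2)] We discard the relators $R$. In their place we take the relators from (1) and the commutators $[s,w]$, where $(s,w)\in S\times\Omega$ runs over the edges of an expander of bounded degree.
\item[(3)] The coefficient of the error term has now grown. We restore it by replacing the new relators with some of their products.
\end{itemize}
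The relators move one step down the series $\{P_mF\}$, while the sizes of all families grow by a bounded factor.

Several ideas are borrowed. Iterating a step with bounded blow-up which restores its own constants is the scheme of Dinur's proof of the PCP theorem \cite{Di}. Our inequality is an affine relative of Ozawa's certificate for $(T)$ \cite{Oz}. Part (1) uses the codes of Tanner and Sipser--Spielman \cite{Ta,SS} and the link between codes and abelian Cayley graphs \cite{AR}; deducing $(T)$ from finite subgroups goes back to \cite{DJ}. Part (2) is a sparse version of Serre's theorem on central extensions \cite[Theorem~1.7.11]{BHV}. Multiplying along the edges of an expander is the derandomized product of \cite{RV} (see also \cite{CMR}). The martingale argument in (3) is adapted from the treatment of metric Markov cotype in \cite{MN}.

\subsection{Organization of the paper}
Section~2 sets up the averaging operators and provides the tools for (2) and (3). In Section~3 we carry out (1) and prove Theorem~\ref{thm:count}. The remaining theorems are deduced in Section~4, which also contains a pro-$p$ version.

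\section{Averaging in Banach spaces}

We write $[N]=\{1,\dots,N\}$ and $[g,h]=g^{-1}h^{-1}gh$. The symbol $\av$ denotes the average over a finite set. For a finite set $I$ and a Banach space $E$, the space $L^2(I;E)$ consists of the functions $f:I\to E$ with norm $\|f\|_2=(\av_i\|f(i)\|^2)^{1/2}$.

\subsection{Uniformly curved spaces}\label{ss:curved}
For a real $I\times I$ matrix $T$, let $\|T\|$ and $\|T\|_E$ be its norms on $L^2(I;\mathbb R)$ and $L^2(I;E)$. We say that $T$ is \emph{fully contractive} if the absolute values of the entries in each row and in each column have sum at most $1$. Following \cite[\S2]{Pi2}, the space $E$ is \emph{uniformly curved} if
$$\sup\{\|T\|_E : T\text{ is fully contractive and }\|T\|\leq\eps\}\to0\quad\text{as }\eps\to0.$$

\begin{Definition}
For an integer $n\geq4$, let $\calE_n$ be the class of real Banach spaces $E$ with the following two properties.
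\begin{itemize}
\item[(E1)] If $T$ is fully contractive and $\|T\|\leq 1/n$, then $\|T\|_E\leq1/4$.
\item[(E2)] Every $E$-valued martingale $g_0,\dots,g_k$ on a finite probability space satisfies $\sum_{l<k}\|g_{l+1}-g_l\|_2^n\leq (n\|g_k\|_2)^n$.
\end{itemize}
\end{Definition}

\begin{Lemma}\label{lem:classes}
Hilbert spaces belong to $\calE_4$. Every uniformly curved space belongs to $\calE_n$ for some $n$.
\end{Lemma}
\begin{proof}
In a Hilbert space $\|T\|_E=\|T\|$ and martingale differences are orthogonal. If $E$ is uniformly curved, then (E1) holds for large $n$, and $E$ is superreflexive \cite{Pi2} (see also \cite[Theorem~3.18]{Op2}). By Pisier's theorem \cite{Pi1}, for superreflexive $E$ there are $q\geq2$ and $c$ such that $(\sum_{l<k}\|g_{l+1}-g_l\|_2^q)^{1/q}\leq c\|g_k\|_2$ for all $E$-valued martingales. Thus (E2) holds for $n\geq\max\{q,c\}$.
\end{proof}

\noindent{\bf Conventions.} In Sections~2 and~3 we fix $n$. An \emph{action} is an action by affine isometries on some $E\in\calE_n$. A \emph{constant} depends only on $p$, $n$ and the real parameters named in the statement. No object that we construct depends on $E$ or on the action, and all inequalities are asserted for all actions and all points. A reader interested only in $(T)$ may take $E$ to be a Hilbert space.

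\begin{Lemma}\label{lem:expander}
For every $\eta>0$ there is a constant $b=b(\eta)$, a power of $p$, such that for every $N$ there are permutations $\sigma_1,\dots,\sigma_b$ of $[N]$ satisfying
$$\Big(\av_i\big\|\av_j z_{\sigma_j(i)}-\av_{l}z_{l}\big\|^2\Big)^{1/2}\leq\eta\Big(\av_i\|z_i-z\|^2\Big)^{1/2}$$
for all $E\in\calE_n$ and all $z,z_1,\dots,z_N\in E$.
\end{Lemma}
\begin{proof}
Let $\Pi$ be the $N\times N$ matrix with all entries $1/N$. There are expanders of a fixed degree on every number of vertices (see, e.g., \cite[\S2]{Di}), and the adjacency matrix of a regular graph is a sum of permutation matrices. After adding loops we obtain, for every $N$, an average $A$ of $b_1$ permutation matrices with $\|A-\Pi\|\leq\lam_1$. Here $\lam_1<1$ and $b_1$ do not depend on $N$, and $b_1$ is a power of $p$.

Note that $A^k-\Pi=(A-\Pi)^k$. Choose $k$ with $\lam_1^k\leq1/n$. Applying (E1) to $(A^k-\Pi)/2$ gives $\|A^k-\Pi\|_E\leq1/2$, so $\|A^{kl}-\Pi\|_E\leq2^{-l}\leq\eta$ for a suitable constant $l$. The matrix $A^{kl}$ is an average of $b=b_1^{kl}$ permutation matrices. It remains to apply $A^{kl}-\Pi$ to the function $i\mapsto z_i-z$.
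\end{proof}

\subsection{Lists}
\begin{Definition}
A \emph{list} in a group $F$ is a family $S=(s_i)_{i\in I}$ of elements of $F$, with repetitions allowed, whose \emph{size} $|S|=|I|$ is a power of $p$. Given an action of $F$ on $E$ and $v\in E$, we put
$$Sv=\av_i s_iv,\qquad e_S(v)=\Big(\av_i\|s_iv-v\|^2\Big)^{1/2}.$$
\end{Definition}

The map $v\mapsto Sv$ is affine, and
\begin{gather*}
\|Sv-v\|\leq e_S(v),\qquad \|Su-Sv\|\leq\|u-v\|,\\ |e_S(u)-e_S(v)|\leq2\|u-v\|.
\end{gather*}
We also have $\|ghv-v\|\leq\|gv-v\|+\|hv-v\|$ for $g,h\in F$. These facts will be used without comment. They imply that
\begin{equation}\label{eq:iterate}
\|M_l(\cdots (M_1v))-v\|\leq e_{M_1}(v)+\dots+e_{M_l}(v)
\end{equation}
for any lists $M_1,\dots,M_l$. In particular,
\begin{equation}\label{eq:power}
e_S(S^lv)\leq(2l+1)e_S(v).
\end{equation}

Repeating every entry of $S$ the same number of times changes neither $Sv$ nor $e_S$. To form the \emph{union} $S$ of lists $S_1,\dots,S_k$, we repeat entries until all of them have size $\max|S_i|$, add copies of $S_1$ until the number $k'$ of lists is a power of $p$, and concatenate. Then $e_{S_i}\leq\sqrt{k'}\,e_S$. If $k$ is a power of $p$, then $e_S^2=\av_i e_{S_i}^2$.

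\subsection{Sampling along expanders}
Let $S=(s_i)$ and $M=(w_i)$ be lists, brought to the common size $N=\max\{|S|,|M|\}$. Fix $\eta>0$ and take $\sigma_1,\dots,\sigma_b$ from Lemma~\ref{lem:expander}. We define three lists indexed by $(i,j)\in[N]\times[b]$, writing $s=s_i$ and $w=w_{\sigma_j(i)}$:
$$S*M=(sw),\qquad S^M=(w^{-1}sw),\qquad [S,M]=([s,w]).$$
We say that they are formed \emph{with accuracy $\eta$}. For a random pair $(i,j)$, the entries $s$ and $w$ are uniformly distributed on $S$ and $M$, respectively. Lemma~\ref{lem:expander} shows that the lists $M_{(i)}=(w_{\sigma_j(i)})_{j\in[b]}$ satisfy
\begin{equation}\label{eq:sample}
\Big(\av_i\|M_{(i)}v-Mv\|^2\Big)^{1/2}\leq\eta\, e_M(v).
\end{equation}

\begin{Lemma}\label{lem:sample}
The following hold:
\begin{itemize}
\item[(a)] $\|(S*M)v-S(Mv)\|\leq\eta\,e_M(v)$ and $e_{S*M}\leq e_S+e_M$;
\item[(b)] $e_S(Mv)\leq e_{S^M}(v)+2\eta\,e_M(v)$;
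\item[(c)] $e_S(Mv)\leq e_S(v)+e_{[S,M]}(v)+2\eta\,e_M(v)$.
\end{itemize}
\end{Lemma}
\begin{proof}
Since $(S*M)v=\av_i s_i(M_{(i)}v)$, the first part of (a) follows from \eqref{eq:sample}. The second part follows from the triangle inequality. For (b), observe that
$$\|s_iMv-Mv\|\leq\av_{w\in M_{(i)}}\|s_iwv-wv\|+2\|M_{(i)}v-Mv\|$$
and $\|s_iwv-wv\|=\|w^{-1}s_iwv-v\|$, and take $L^2$-norms in $i$. Finally, (c) follows from (b) because $w^{-1}sw=s[s,w]$.
\end{proof}

\subsection{Reducing the error term}
It is essential in the next lemma that the number $3$ does not depend on $\eps$.

\begin{Lemma}\label{lem:smooth}
For every $\eps>0$ there is a constant $C$ with the following property. For every list $Z$ in $F$ there is a list $Z^+$ in $\la Z\ra$, containing all entries of $Z$ and of size at most $C|Z|$, such that for every action and every point $v$ there is a point $u$ with
$$\|u-v\|\leq3e_{Z^+}(v)\qquad\text{and}\qquad e_Z(u)\leq\eps\, e_{Z^+}(v).$$
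\end{Lemma}
\begin{proof}
Let $Y$ be obtained from $Z$ by adjoining $(p-1)|Z|$ copies of $1$, and put $\nu(u)=(\av_{y\in Y}\|yu-Yu\|^2)^{1/2}$. At least half of the entries of $Y$ equal $1$, so $\|u-Yu\|\leq\sqrt2\,\nu(u)$. Hence
\begin{equation}\label{eq:var}
e_Z(u)=\sqrt p\,e_Y(u)\leq3\sqrt p\,\nu(u).
\end{equation}
Let $\theta=\min\{1,\eps/(9\sqrt p)\}$. Choose a power $L$ of $p$ with $2n(4/L)^{1/n}\leq\theta$, and let $\eta=\theta/(3L^{5/2})$.

Let $Y_0$ consist of $|Y|$ copies of $1$, and let $Y_{l+1}=Y_l*Y$, formed with accuracy $\eta$. The index sets of these lists satisfy $I_{l+1}=I_l\times[b]$. We define $Z^+$ to be the union of $Y_1,\dots,Y_L$. The list $Y_1$ is a repetition of $Y$, so $Z^+$ contains the entries of $Z$.

Fix an action and a point $v$. Put $e=e_{Z^+}(v)$ and $u_j=Y^jv$. Since $e^2=\av_{1\leq l\leq L}e_{Y_l}(v)^2$, we have $e_Y(v)\leq\sqrt L\,e$. By \eqref{eq:power}, $e_Y(u_j)\leq3L^{3/2}e$ for $j\leq L$.

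Let $0\leq k\leq L$. For $i\in I_k$ and $l\leq k$, let $w_l(i)$ be the entry of $Y_l$ indexed by the projection of $i$ to $I_l$. Let $\mathbb E_l$ be the conditional expectation with respect to this projection. Define $f_l\in L^2(I_k;E)$ by
$$f_l(i)=w_l(i)u_{k-l}-v.$$
Then $f_0$ is the constant $u_k-v$, and
$$\|f_k\|_2=e_{Y_k}(v),\qquad \|f_{l+1}-f_l\|_2=\nu(u_{k-l-1}).$$
By \eqref{eq:sample}, $\|\mathbb E_lf_{l+1}-f_l\|_2\leq\eta\,e_Y(u_{k-l-1})\leq\theta e/L$. Therefore the martingale $g_l=\mathbb E_lf_k$ satisfies $\|g_l-f_l\|_2\leq\theta e$ for all $l$. Taking $l=0$, we get
\begin{equation}\label{eq:near}
\|u_k-v\|\leq e_{Y_k}(v)+\theta e\qquad(0\leq k\leq L).
\end{equation}

Call $j\in\{0,\dots,L\}$ \emph{good} if $e_{Y_j}(v)\leq2e$. Fewer than $L/4$ indices fail to be good. Choose a good $k>L/2$, and consider the functions $f_l$ and $g_l$ for this $k$. There are more than $L/4$ good indices $j<k$, and $\|g_k\|_2\leq 2e$. By (E2), one of these indices satisfies
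$$\|g_{k-j}-g_{k-j-1}\|_2\leq2n(4/L)^{1/n}e\leq\theta e.$$
For this $j$ we have $\nu(u_j)=\|f_{k-j}-f_{k-j-1}\|_2\leq3\theta e$. By \eqref{eq:var} and \eqref{eq:near}, the point $u=u_j$ has the required properties.
\end{proof}

\section{Kazhdan groups with few relators}

\subsection{Relators from expander codes}
Let $R$ be a list. Making the group $\la R\ra$ elementary abelian would give it a fixed point in every action, but would take about $|R|^2$ relators. We now show that a linear number of these relators is enough.

\begin{Proposition}\label{prop:code}
For every $\eps>0$ there are constants $C$ and $K$ with the following property. For every list $R$ in a group $F$ there are a list $\Omega$ in $\la R\ra$ and a list $Z$ in $\Phi(\la R\ra)$, both of size at most $C|R|$, such that
$$e_R(\Omega v)+e_\Omega(\Omega v)\leq\eps\,e_\Omega(v)+K e_Z(v).$$
\end{Proposition}

\begin{proof}
{\bf Step 1:} \emph{Choice of constants.}
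By the Gilbert--Varshamov bound there is $\delta\in(0,1)$, depending only on $p$, with the following property: for every $b$ there is a subspace $V_b\subseteq\Fp^b$ of codimension at most $b/4$ whose nonzero vectors have at least $\delta b$ nonzero coordinates. Choose $k_0$ with $(1-\delta^2)^{k_0}\leq1/n$, and then $s\geq2$ with $2^{3-s}(p+sk_0)\leq\eps$. Put
$$k=sk_0,\qquad\eta=2^{-s}/(4k^2),\qquad b=b(\eta).$$

Write $R=(r_1,\dots,r_N)$. By repeating entries we may assume that $N\geq b$. It suffices to treat the case where $F$ is freely generated by $r_1,\dots,r_N$, since the general case follows by mapping this free group onto $\la R\ra$. Denote by $\bar g$ the image of $g\in F$ in $F/\Phi(F)\cong\Fp^N$.

\smallskip
{\bf Step 2:} \emph{The code.}
Let $I=[pN/b]$, and let $\sigma_1,\dots,\sigma_b$ be the permutations of $I$ given by Lemma~\ref{lem:expander}. Consider the bipartite graph with two copies of $I$ as vertices and with edge set $J=I\times[b]$, where $(i,j)$ joins the left vertex $i$ to the right vertex $\sigma_j(i)$. The \emph{star} of a vertex is the set of $b$ edges containing it. We identify each star with $[b]$ by means of the second coordinate.

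The functions $J\to\Fp$ whose restrictions to all stars lie in $V_b$ form a space of dimension at least $pN-2|I|b/4=pN/2\geq N$. Choose an $N$-dimensional subspace $V$ of it, and edges $y_1,\dots,y_N$ such that $f\mapsto(f(y_1),\dots,f(y_N))$ is an isomorphism $V\to\Fp^N$. For each $y\in J$ there are unique $a_{y,l}\in\{0,\dots,p-1\}$ with $f(y)=\sum_la_{y,l}f(y_l)$ for all $f\in V$. Put
$$x_y=r_1^{a_{y,1}}\cdots r_N^{a_{y,N}}.$$
Then $x_{y_l}=r_l$. Moreover, for every character $\chi$ of $F/\Phi(F)$ there is $f\in V$ such that
\begin{equation}\label{eq:char}
\chi(\bar x_y)=\zeta^{f(y)}\quad\text{for all }y\in J,
\end{equation}
where $\zeta$ is a fixed primitive $p$th root of unity.

\smallskip
{\bf Step 3:} \emph{The lists.}
Let $B$ be the list of all $x_y^a$ with $y\in J$ and $0\leq a<p$. It has size $p^2N$ and contains $R$, so $e_R\leq p\,e_B$.

For a left vertex $i$, let $J_i$ be the family of $b^2$ edges obtained by concatenating the stars of the right vertices $\sigma_1(i),\dots,\sigma_b(i)$. It contains the star of $i$. Let $B_i$ be the list of all $x_y^a$ with $y\in J_i$ and $0\leq a<p$, and let $B_i^k$ be the list of all products of $k$ entries of $B_i$. We define $\Omega$ to be the concatenation of the lists $B_i^k$ for $i\in I$. Each of the $k$ factors of a random entry of $\Omega$ is uniformly distributed on $B$, so $e_\Omega\leq k\,e_B$. Thus
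\begin{equation}\label{eq:RB}
e_R+e_\Omega\leq(p+k)e_B.
\end{equation}

Let $Z_i$ be the set of all $w^{-1}w'$, where $w$ and $w'$ are products of at most $b^2+k+1$ entries of $B_i$ and $\bar w=\bar w'$. Then $Z_i\subset\Phi(F)$, and $|Z_i|\leq c$ for a constant $c$ which we take to be a power of $p$. Pad each $Z_i$ with copies of $1$ to a list of size $c$, and let $Z$ be the concatenation of these lists. The sizes of $\Omega$ and $Z$ are at most a constant times $N$.

Fix an action and a point $v$, and put $m_i=\max_{z\in Z_i}\|zv-v\|$. Then $\|wv-w'v\|\leq m_i$ for all $w,w'$ as above, and
\begin{equation}\label{eq:mi}
\big(\av_i m_i^2\big)^{1/2}\leq\sqrt c\,e_Z(v).
\end{equation}

\smallskip
{\bf Step 4:} \emph{The local estimate.}

\begin{Claim}\label{claim:local}
Let $y$ be an edge in the star of the left vertex $i$, and let $x=x_y^a$ with $0\leq a<p$. Then
$$\|xB_i^kv-B_i^kv\|\leq2^{-s}\|xv-v\|+3m_i.$$
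\end{Claim}
\begin{proof}
Let $H$ be the subgroup of $F/\Phi(F)$ generated by the image of $B_i$. On functions $\psi$ on $H$ consider the commuting operators
$$(T\psi)(h)=\av_{w\in B_i}\psi(h\bar w),\qquad (Q\psi)(h)=\av_{0\leq l<p}\psi(h\bar x^l).$$
On scalar functions, $1-Q$ is the orthogonal projection onto the span of the characters $\chi$ of $H$ with $\chi(\bar x)\neq1$. Extend such a character to $F/\Phi(F)$, and take $f\in V$ as in \eqref{eq:char}. The eigenvalue of $T$ on $\chi$ is the proportion of edges in $J_i$ at which $f$ vanishes.

Since $f(y)\neq0$, we have $f(i,j)\neq0$ for at least $\delta b$ values of $j$. For each such $j$, the function $f$ is nonzero on the star of the right vertex $\sigma_j(i)$, and hence on at least $\delta b$ of its edges. So the eigenvalue lies in $[0,1-\delta^2]$, and $\|T^{k_0}(1-Q)\|\leq1/n$. The matrix $T^{k_0}(1-Q)/2$ is fully contractive, so (E1) gives $\|T^{k_0}(1-Q)\|_E\leq1/2$. Taking the $s$th power, we get
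\begin{equation}\label{eq:decay}
\|T^k(1-Q)\|_E\leq2^{-s}.
\end{equation}

For each $h\in H$ choose a product $\tau(h)$ of at most $b^2$ entries of $B_i$ with image $h$. Define $\psi:H\to E$ by $\psi(h)=\tau(h\bar x)v-\tau(h)v$. Then $Q\psi=0$. Since $\tau(h\bar x)v$ is within $m_i$ of $\tau(h)xv$, we have $\|\psi(h)\|\leq\|xv-v\|+m_i$ for all $h$. By \eqref{eq:decay},
$$\|T^k\psi\|_2\leq2^{-s}\|xv-v\|+m_i.$$
On the other hand, $H$ is abelian. So for every $h$ the vector
$$(T^k\psi)(h)=\av_{w\in B_i^k}\big(\tau(h\bar x\bar w)v-\tau(h\bar w)v\big)$$
is within $2m_i$ of
$$\av_{w\in B_i^k}\big(\tau(h)xwv-\tau(h)wv\big)=\tau(h)(xB_i^kv)-\tau(h)(B_i^kv).$$
The last vector has norm $\|xB_i^kv-B_i^kv\|$, and the claim follows.
\end{proof}

{\bf Step 5:} \emph{Comparing the local averages.}
Given a point $u$, let $z_l$ be the average of the points $x_y^au$, where $y$ runs over the star of the right vertex $l$ and $0\leq a<p$. Then $B_iu=\av_jz_{\sigma_j(i)}$ and $Bu=\av_lz_l$. Lemma~\ref{lem:expander}, with $z=u$, gives
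$$\big(\av_i\|B_iu-Bu\|^2\big)^{1/2}\leq\eta\,e_B(u).$$
Replacing the factors of $B_i^k$ by $B$ one at a time, we see that $\|B_i^kv-B^kv\|\leq\sum_{l<k}\|B_i(B^lv)-B(B^lv)\|$. Together with \eqref{eq:power} this yields
$$\big(\av_i\|B_i^kv-B^kv\|^2\big)^{1/2}\leq\eta\sum_{l<k}(2l+1)e_B(v)=\eta k^2e_B(v).$$
Since $\Omega v=\av_iB_i^kv$, it follows that
\begin{equation}\label{eq:global}
\big(\av_i\|B_i^kv-\Omega v\|^2\big)^{1/2}\leq2\eta k^2e_B(v).
\end{equation}

Let $x=x_y^a$ be an entry of $B$, and let $i$ be the left end of $y$. By Claim~\ref{claim:local},
$$\|x\Omega v-\Omega v\|\leq2^{-s}\|xv-v\|+3m_i+2\|B_i^kv-\Omega v\|.$$
Take $L^2$-norms over the entries of $B$. By \eqref{eq:mi}, \eqref{eq:global} and the choice of $\eta$,
$$e_B(\Omega v)\leq2^{1-s}e_B(v)+3\sqrt c\,e_Z(v).$$
Since $e_B(v)\leq e_B(\Omega v)+2e_\Omega(v)$ and $s\geq2$, this implies $e_B(v)\leq4e_\Omega(v)+6\sqrt c\,e_Z(v)$. Substituting back, we get
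$$e_B(\Omega v)\leq2^{3-s}e_\Omega(v)+6\sqrt c\,e_Z(v).$$
The proposition now follows from \eqref{eq:RB} and the choice of $s$.
\end{proof}

\subsection{Contracting pairs}
From now on $\lam=1/50$.

\begin{Definition}
A pair $(S,R)$ of lists in $F$ is \emph{contracting} if the following hold for every action of $F$:
\begin{itemize}
\item[(C1)] $e_S(Sv)\leq\lam e_S(v)+8e_R(v)$ for all $v$;
\item[(C2)] a point fixed by all entries of $S$ and $R$ is fixed by $F$.
\end{itemize}
\end{Definition}

\begin{Lemma}\label{lem:fixed}
If $(S,R)$ is contracting, then $F/\lla R\rra$ has $(F_E)$ for all $E\in\calE_n$.
\end{Lemma}
\begin{proof}
In an action of $F/\lla R\rra$ the function $e_R$ vanishes identically. Hence $\|S^{l+1}v-S^lv\|\leq e_S(S^lv)\leq\lam^le_S(v)$. So the points $S^lv$ converge to a point fixed by all entries of $S$, and (C2) applies.
\end{proof}

The next result is the induction step.

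\begin{Proposition}\label{prop:step}
There is a constant $C$ with the following property. Let $(S,R)$ be a contracting pair in $F$ with $|S|,|R|\leq N$, and let $\Lambda$ be a normal subgroup of $F$ containing $R$. Then there is a contracting pair $(S',R')$ such that $|S'|,|R'|\leq CN$ and $R'$ lies in $\Lambda'=[\Lambda,F]\Lambda^p$.
\end{Proposition}

\begin{proof}
We apply a bounded number of the constructions described above, each with constant parameters. Hence every list below has size at most a constant times $N$. Put $\eps=10^{-6}$.

\smallskip
{\bf Step 1:} \emph{New relators.}
Apply Proposition~\ref{prop:code} to $R$ and $\eps$. We obtain a list $\Omega$ in $\Lambda$ and a list in $\Phi(\la R\ra)\subseteq\Lambda'$. Let $Z$ be the union of the latter list and $[S,\Omega]$, formed with accuracy $\eps/2$. Then $Z$ lies in $\Lambda'$. By Lemma~\ref{lem:sample}(c) and Proposition~\ref{prop:code}, there is a constant $K\geq1$ such that for all points $u$
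\begin{align}
e_S(\Omega u)&\leq e_S(u)+\eps e_\Omega(u)+Ke_Z(u),\label{eq:A}\\
e_R(\Omega u)+e_\Omega(\Omega u)&\leq\eps e_\Omega(u)+Ke_Z(u).\label{eq:B}
\end{align}

Put $a(u)=e_S(u)+e_\Omega(u)$, and note that $|a(u)-a(u')|\leq4\|u-u'\|$. Let
$$(M_1,\dots,M_5)=(\Omega,S,\Omega,S,\Omega).$$
Given a point $v$, set $v_0=v$ and $v_l=M_lv_{l-1}$ for $1\leq l\leq5$. By \eqref{eq:iterate} we have $\|v_l-v\|\leq3a(v)$, and hence
\begin{equation}\label{eq:seven}
e_S(v_l)\leq7a(v),\qquad e_\Omega(v_l)\leq7a(v).
\end{equation}

\smallskip
{\bf Step 2:} \emph{Moving the errors to the point $v$.}
In this step and the next, all lists are formed with accuracy $\eta=\eps/(56K)$. For $0\leq l\leq4$ let
$$Z^{(l)}=\big(\cdots(Z^{M_l})^{M_{l-1}}\cdots\big)^{M_1},$$
so that $Z^{(0)}=Z$. Applying Lemma~\ref{lem:sample}(b) $l$ times and using \eqref{eq:seven}, we get $e_Z(v_l)\leq e_{Z^{(l)}}(v)+56\eta\,a(v)$. Let $Z'$ be the union of $Z^{(0)},\dots,Z^{(4)}$. Its entries are conjugates of entries of $Z$, so it lies in $\Lambda'$. There is a constant $K_1\geq1$ such that
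$$Ke_Z(v_l)\leq\eps a(v)+K_1e_{Z'}(v)\qquad(0\leq l\leq4).$$
Put $\rho=8\eps a(v)+K_1e_{Z'}(v)$. By \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:seven}, for $l=0,2,4$ we have
\begin{equation}\label{eq:rho}
e_S(v_{l+1})\leq e_S(v_l)+\rho,\qquad e_R(v_{l+1})+e_\Omega(v_{l+1})\leq\rho.
\end{equation}

\smallskip
{\bf Step 3:} \emph{Contraction.}
For $l=0,2$, condition (C1) at the point $v_{l+1}$ and \eqref{eq:rho} give $e_S(v_{l+2})\leq\lam e_S(v_l)+9\rho$. Hence $e_S(v_4)\leq\lam^2a(v)+10\rho$. Using \eqref{eq:rho} once more, we get
$$a(v_5)\leq\lam^2a(v)+12\rho.$$
Define
$$S'=M_5*(M_4*(M_3*(M_2*M_1))).$$
By Lemma~\ref{lem:sample}(a), the displacement functions of $S'$ and of its partial products are at most $3a$ at every point. Four applications of the same lemma then give $\|S'v-v_5\|\leq12\eta\,a(v)$. Since $48\eta\leq8\eps$ and $104\eps\leq\lam^2$, we obtain
\begin{equation}\label{eq:contract}
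a(S'v)\leq\lam^2a(v)+13\rho\leq2\lam^2a(v)+13K_1e_{Z'}(v).
\end{equation}
Also $a(v)\leq a(S'v)+4e_{S'}(v)$, so \eqref{eq:contract} implies
\begin{equation}\label{eq:control}
a(v)\leq8e_{S'}(v)+26K_1e_{Z'}(v).
\end{equation}
Now combine $e_{S'}\leq3a$ with \eqref{eq:contract} and \eqref{eq:control}. As $48\lam^2\leq\lam$, we conclude that
\begin{equation}\label{eq:almost}
e_{S'}(S'v)\leq\lam e_{S'}(v)+40K_1e_{Z'}(v)\qquad\text{for all }v.
\end{equation}

\smallskip
{\bf Step 4:} \emph{Restoring the constant.}
Let $R'=(Z')^+$ be the list given by Lemma~\ref{lem:smooth} for the parameter $1/(40K_1)$. It lies in $\la Z'\ra\subseteq\Lambda'$. Given $v$, take the point $u$ from that lemma and apply \eqref{eq:almost} at $u$:
\begin{align*}
e_{S'}(S'v)&\leq e_{S'}(S'u)+2\|u-v\|\\
&\leq\lam e_{S'}(u)+40K_1e_{Z'}(u)+2\|u-v\|\\
&\leq\lam e_{S'}(v)+e_{R'}(v)+(2+2\lam)\|u-v\|\\
&\leq\lam e_{S'}(v)+8e_{R'}(v).
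\end{align*}
Thus $(S',R')$ satisfies (C1).

Finally, suppose that $v$ is fixed by all entries of $S'$ and $R'$. Then $e_{Z'}(v)=0$, so $a(v)=0$ by \eqref{eq:control}. Hence $v_1=v$ and $\rho=0$, and \eqref{eq:rho} gives $e_R(v)=0$. So $v$ is fixed by all entries of $S$ and $R$, and therefore by $F$. This proves (C2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}
By Lemma~\ref{lem:classes}, Theorem~\ref{thm:count} follows from the case $n=4$ of the next result.

\begin{Theorem}\label{thm:countE}
For every $n\geq4$ there is $C=C(p,n)$ with the following property. If $F$ is free of rank $d\geq1$ and $m\geq1$, then there is a set $R\subset P_mF$ such that $|R|\leq C^md$ and $F/\lla R\rra$ has $(F_E)$ for all $E\in\calE_n$.
\end{Theorem}
\begin{proof}
Let $S_1=R_1$ be a basis of $F$, padded with copies of $1$ to a list of size at most $pd$. The pair $(S_1,R_1)$ is contracting, since $e_{S_1}(S_1v)\leq3e_{R_1}(v)$ by \eqref{eq:power}. Let $C\geq p$ be as in Proposition~\ref{prop:step}. Applying that proposition successively with $\Lambda=P_1F,P_2F,\dots$, we obtain contracting pairs $(S_m,R_m)$ such that $R_m$ lies in $P_mF$ and $|S_m|,|R_m|\leq C^md$. Now apply Lemma~\ref{lem:fixed}.
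\end{proof}

\section{Constructing Kazhdan quotients}

\subsection{Relators of small weight}
In this subsection $F$ is either the free group or the free pro-$p$ group on a finite set $X$, and $D$ is a degree function on $F$. The subgroups $F_j=\{f\in F:D(f)\geq j\}$ are normal of $p$-power index, and they satisfy $[F_i,F_j]\subseteq F_{i+j}$ and $F_j^p\subseteq F_{pj}$ (see \cite[\S2.1]{Er2}). By induction on $m$ it follows that
\begin{equation}\label{eq:depth}
P_m(F_j)\subseteq F_{mj}.
\end{equation}

\begin{Proposition}\label{prop:cheap}
Let $\Delta$ be a finitely generated abstract subgroup of $F$, and let $n\geq4$, $t\in(0,1)$ and $\eps>0$. There is a finite set $R'\subset\Delta$ such that $H_{D,R'}(t)<\eps$ and the quotient of $\Delta$ by the normal closure of $R'$ in $\Delta$ has $(F_E)$ for all $E\in\calE_n$.
\end{Proposition}
\begin{proof}
Let $C$ be as in Theorem~\ref{thm:countE}, and choose $j$ with $Ct^j<1$. The group $\Delta_j=\Delta\cap F_j$ has finite index in $\Delta$, so it is a quotient of a free group of some finite rank $d\geq1$. Choose $m$ with $d(Ct^j)^m<\eps$. Apply Theorem~\ref{thm:countE} to this free group and $m$, and let $R'$ be the image of the resulting set in $\Delta_j$. By \eqref{eq:depth}, $R'\subset F_{mj}$, so $H_{D,R'}(t)\leq C^md\,t^{mj}<\eps$.

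Consider an action of $\Delta$ on $E\in\calE_n$ in which $R'$ acts trivially. By the choice of $R'$, the subgroup $\Delta_j$ fixes a point. The $\Delta$-orbit of this point is finite, and its barycenter is fixed by $\Delta$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Part (a) is Proposition~\ref{prop:cheap} with $\Delta=F$ and $n=4$.

For (b), enumerate the pairs $(\Delta,n)$, where $\Delta$ is a finitely generated subgroup of $F$ and $n\geq4$. Apply Proposition~\ref{prop:cheap} to the $k$th pair with $\eps/2^{k+1}$ in place of $\eps$, and let $R'$ be the union of the resulting sets. Then $H_{D,R'}(t)<\eps$. Every finitely generated subgroup of $\la X\mid R'\ra$ is the image of some $\Delta$, and $(F_E)$ passes to quotients. So such a subgroup has $(F_E)$ for all $E\in\bigcup_n\calE_n$, and Lemma~\ref{lem:classes} completes the proof.
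\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sub}]
Let $\Gamma=\la X\mid R\ra$ satisfy \eqref{eq:GS} for $D$ and $t$. Choose $\eps>0$ with
$$1-H_{D,X}(t)+H_{D,R}(t)+2\eps<0.$$
Let $R'$ be given by Theorem~\ref{thm:weight}(a). The group $\Gamma'=\la X\mid R\cup R'\ra$ satisfies \eqref{eq:GS} for the same $D$ and $t$. It is a quotient of both $\Gamma$ and $\la X\mid R'\ra$, so it has $(T)$. This proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:sub}, define $\Gamma'$ in the same way using Theorem~\ref{thm:weight}(b). Let $\pi:F\to\Gamma'$ be the natural map, and let $\Lambda=\bigcap_j\pi(F_j)$. Then $\Gamma'/\Lambda$ is residually-$p$, and its finitely generated subgroups inherit the required fixed point properties from those of $\Gamma'$. Each of the countably many elements of $\Lambda$ has preimages in $F$ of arbitrarily large degree. So there is a set $R''\subset F$ with $\pi(R'')=\Lambda$ and $H_{D,R''}(t)<\eps$. The presentation $\la X\mid R\cup R'\cup R''\ra$ of $\Gamma'/\Lambda$ satisfies \eqref{eq:GS} for $D$ and $t$.
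\end{proof}

The same argument applies to pro-$p$ groups; compare \cite[Theorem~4.6]{Er2}.

\begin{Theorem}
Let $G$ be a GS (resp.\ GGS) pro-$p$ group, and let $\Gamma$ be a countable subgroup of $G$. Then $G$ has a GS (resp.\ GGS) quotient in which the image of every finitely generated subgroup of $\Gamma$ has $(F_E)$ for every uniformly curved $E$.
\end{Theorem}
\begin{proof}
Take a pro-$p$ presentation of $G$ satisfying \eqref{eq:GS}, and let $F$ be the free pro-$p$ group on its generators. Lift $\Gamma$ to a countable subgroup of $F$. Apply Proposition~\ref{prop:cheap} to all finitely generated subgroups of this lift and all $n$, as in the proof of Theorem~\ref{thm:weight}(b). The total weight of the resulting relators can be made so small that adding them preserves \eqref{eq:GS}.
\end{proof}

We have not been able to replace uniformly curved spaces by all uniformly convex ones. Condition (E1) was used only in Lemma~\ref{lem:expander} and in \eqref{eq:decay}. For the former, one may hope to use super-expanders \cite{MN}. The latter needs a bound which is independent of the length of the local code, and we know no substitute for it.

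\begin{Question}
Does every Golod-Shafarevich group have a Golod-Shafarevich quotient with $(F_E)$ for all uniformly convex Banach spaces $E$?
\end{Question}

\end{document}
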